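\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CONGEST}{\textsf{CONGEST}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title{Deterministic Network Decompositions in $O(\log^2 n)$ Rounds\\ using Small Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The randomized algorithm of Linial and Saks computes a network decomposition with $O(\log n)$ colors and diameter $O(\log n)$ in $O(\log^2 n)$ rounds.
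We give a deterministic algorithm with the same three bounds that uses $O(\log n)$-bit messages.
It decomposes any power graph $G^k$ in $O(k\log^2 n)$ rounds, and it tolerates very long identifiers.
This improves the result of Ghaffari and Portmann [DISC'19] as well as the best deterministic bounds obtained since then:
$\tO(\log^3 n)$ rounds with small messages [Ghaffari, Grunau, Haeupler, Ilchi, and Rozho\v{n}, SODA'23],
$\tO(k\log^3 n)$ rounds for $G^k$ [Maus, Peltonen, and Uitto, PODC'23],
and $\tO(\log^2 n)$ rounds with unbounded messages [Ghaffari and Grunau, FOCS'24].
As in the work of Linial and Saks, the diameter is weak, but the clusters of each color come with vertex-disjoint trees of small depth.
We obtain strong diameter $O(\log n)$ in $O(\log^2 n)$ rounds with unbounded messages, and in $O(\log^3 n)$ rounds with small messages.
We also get faster deterministic algorithms for sparse neighborhood covers and for simulating sequential local algorithms.
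\end{abstract}

\section{Introduction}

We show that network decompositions with logarithmically many colors and logarithmic diameter can be computed deterministically, with small messages, as fast as by the classical randomized algorithms.
The construction applies to all power graphs, and it has consequences for neighborhood covers, minimum spanning trees, and sequential local algorithms.

Section~\ref{sec:nd} defines network decompositions and reviews the known constructions.
Section~\ref{sec:results} states the results, and Section~\ref{sec:overview} explains the method and its relation to earlier work.

\paragraph{Model:}
The network is an undirected graph $G=(V,E)$ on $n$ nodes with distinct identifiers.
In each synchronous round, a node may send a message to each of its neighbors.
In the \CONGEST{} model \cite{Pel00}, identifiers and messages have $O(\log n)$ bits.
In the \LOCAL{} model \cite{Lin92}, messages may be arbitrarily long.
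Following \cite{GP19}, we also consider networks with at most $N$ nodes, $S$-bit identifiers, and $O(S)$-bit messages, where $S$ may be much larger than $\log N$.
This setting arises when a randomized algorithm leaves behind small components of a large network.
All nodes know the parameters $n$ (or $N$ and $S$) and $k$.

\subsection{Network Decompositions}
\label{sec:nd}

A $(c,d)$ \emph{network decomposition} of a graph $H$, a notion due to Awerbuch et al.~\cite{AGLP89}, partitions the nodes into clusters of diameter at most $d$ and colors the clusters with $c$ colors, so that no edge joins two clusters of the same color.
The diameter is \emph{strong} if distances are measured in the subgraph induced by the cluster, and \emph{weak} if they are measured in $H$.
An algorithm can go through the colors in order and let all clusters of one color work at the same time, which takes $O(cd)$ rounds in the \LOCAL{} model.

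Many applications need a decomposition of the power graph $G^k$, so that clusters of the same color are more than $k$ hops apart in $G$.
With unbounded messages, this only costs a factor $k$ in the running time.
With small messages, $G^k$ cannot be simulated directly.
One then also wants each cluster to come with a shallow tree in $G$ on which it can communicate without interference.

Every graph has an $(O(\log n),O(\log n))$ decomposition \cite{AP90,LS93}, and the product of these parameters is optimal up to a factor $O((\log\log n)^2)$; see the discussion in \cite{GG24}.

\paragraph{State of the Art---Deterministic Constructions:}
The first algorithms \cite{AGLP89,PS92} had superpolylogarithmic parameters and running times.
Improving on Ghaffari and Kuhn \cite{GK18}, Ghaffari and Portmann \cite{GP19} computed a $(g(N),g(N))$ decomposition of $G^k$ in $k\,g(N)\log^* S$ rounds with $O(S)$-bit messages, where $g(N)=2^{O(\sqrt{\log N})}$.
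Rozho\v{n} and Ghaffari \cite{RG20} then made all bounds polylogarithmic.
Ghaffari, Grunau, and Rozho\v{n} \cite{GGR21} obtained an $(O(\log n),O(\log^2 n))$ weak-diameter decomposition in $O(\log^5 n)$ \CONGEST{} rounds, with a quality that does not depend on the identifiers.
Strong-diameter versions followed in \cite{CG21,REGH22}.

To our knowledge, the following three results are the best so far.
Here $\tO$ hides factors polynomial in $\log\log n$.
In \CONGEST{}, Ghaffari, Grunau, Haeupler, Ilchi, and Rozho\v{n} \cite{GGHIR23} compute a decomposition with $O(\log n)$ colors and strong diameter $O(\log n\cdot\log\log\log n)$ in $\tO(\log^3 n)$ rounds.
Maus, Peltonen, and Uitto \cite[Theorem A.1]{MPU23} adapt that algorithm to $G^k$.
They use $O(\log n\log\log n)$ colors and $\tO(k\log^3 n)$ rounds, and their clusters have weak diameter $O(k\log n)$ in $G$.
In \LOCAL{}, Ghaffari and Grunau \cite{GG24} compute a strong-diameter $(O(\log n),O(\log n))$ decomposition in $\tO(\log^2 n)$ rounds; see \cite{CD26} for a recent extension with the same running time.

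\paragraph{State of the Art---Randomized Constructions:}
Linial and Saks \cite{LS93} compute a weak-diameter $(O(\log n),O(\log n))$ decomposition in $O(\log^2 n)$ rounds, with high probability.
Elkin and Neiman \cite{EN16} achieve strong diameter within the same bounds, using the random shifts of Miller, Peng, and Xu \cite{MPX13}.
Both algorithms use small messages.
As noted in \cite{GG24}, the colors of the Linial--Saks construction can be built in parallel in the \LOCAL{} model, although using the decomposition still takes $O(\log^2 n)$ rounds.

\subsection{Our Results}
\label{sec:results}

\begin{theorem}
\label{thm:main}
For every $k\ge1$, a weak-diameter $(O(\log N),O(\log N))$ network decomposition of $G^k$ can be computed deterministically in
\[
O\Big(k\log^2 N\cdot\Big(1+\frac{\log^* S}{\log\log N}\Big)\Big)
\]
rounds, in any network $G$ with at most $N$ nodes, $S$-bit identifiers, and $O(S)$-bit messages.
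Each cluster is contained in a tree of $G$ of depth $O(k\log N)$, which is also computed, and the trees of each color are vertex-disjoint.
In particular, the algorithm takes $O(k\log^2 n)$ rounds in the \CONGEST{} model.
\end{theorem}

The theorem has three features.
(A) The number of colors, the diameter, and the running time are those of Linial and Saks, with no further factor of $\log\log n$ or $\log^* n$.
(B) It is faster than all earlier deterministic algorithms, including those with unbounded messages, and it saves more than a logarithmic factor over those with small messages.
(C) The identifiers have no effect on the quality of the decomposition, and they have no effect on the running time as long as $\log^* S=O(\log\log N)$.

If the clusters themselves must be connected, we get the following.

\begin{theorem}
\label{thm:strong}
For every $k\ge1$, a strong-diameter $(O(\log n),O(\log n))$ network decomposition of $G^k$ can be computed deterministically in $O(k\log^2 n)$ rounds of \LOCAL{}, and in $O(k\log^3 n)$ rounds of \CONGEST{}.
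\end{theorem}

The first bound removes the $\mathrm{poly}(\log\log n)$ overhead of \cite{GG24}.
The second removes the corresponding overhead of \cite{GGHIR23}, and also the factor $\log\log\log n$ in their diameter.

Two questions remain open.
We do not achieve strong diameter and $O(\log^2 n)$ rounds simultaneously in \CONGEST{}, as \cite{EN16} does with randomness.
We also do not know whether a deterministic algorithm can use $o(\log^2 n)$ rounds, even in \LOCAL{}.
The constants in our bounds are very large, and we have not tried to optimize them.

\subsection*{Applications: Neighborhood Covers, MST, and Beyond}

\paragraph{Neighborhood Covers and MST:}
An \emph{$s$-sparse $k$-neighborhood cover of diameter $d$} \cite{AP90} is a family of node sets, each inducing a subgraph of diameter at most $d$, such that every node lies in at most $s$ sets and every ball of radius $k$ lies inside some set.
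The known transformation \cite{GK18,GP19}, applied to the decomposition of \cite{MPU23}, takes $\tO(k\log^3 n)$ rounds.
In Appendix~\ref{app:cover} we prove the following.

\begin{corollary}
\label{cor:cover}
For every $k\ge1$, an $O(\log n)$-sparse $k$-neighborhood cover of diameter $O(k\log n)$ can be computed deterministically in $O(k\log^2 n)$ rounds of \CONGEST{}.
\end{corollary}

In Elkin's approach to minimum spanning trees \cite{Elk04}, this cover gives a deterministic running time of $O(\mu\log^2 n+\sqrt n\log n\log^* n)$, where $\mu$ is the MST-radius (Corollary~\ref{cor:mst}).

\paragraph{Sequential Local Algorithms:}
Every deterministic \textsf{SLOCAL} algorithm \cite{GKM17} of locality $r$ can be run in $O(r\log^2 n)$ deterministic \LOCAL{} rounds (Corollary~\ref{cor:slocal}).
The previous bound was $\tO(r\log^2 n)$ \cite{GG24}.

\subsection{Method Overview and Comparison with Prior Approaches}
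\label{sec:overview}

We use the \emph{head starts} of \cite{MPX13,EN16}.
Each node $v$ has a number $h(v)$, and a node $u$ joins the cluster of $v$ if $h(v)-d(u,v)$ exceeds the corresponding value of every other node by a margin.
With exponentially distributed head starts, this clusters a constant fraction of the nodes.
The algorithm of \cite{GGHIR23} derandomizes this distribution in $O(\log n)$ steps, and it does so again for every color.
The algorithm of \cite{GG24} shares work between the colors, through a deterministic sampling procedure for polynomially large sets that is implemented with large messages.

\paragraph{One random walk for all colors:}
We let the head starts perform a random walk instead.
In each of $T=O(\log n)$ steps, every head start grows by $0$ or $1$ according to a fair coin, and \emph{every step defines one color}.
To see why this works, consider the sum $Z(u)=\sum_v 2^{h(v)-d(u,v)}$.
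If $u$ is not clustered, then no single term dominates this sum.
By strict concavity of the logarithm, $\log Z(u)$ then grows by $1/2+\Omega(1)$ in expectation.
Each individual head start, however, grows at rate only $1/2$, and $\log Z(u)\le\log n+\max_v h(v)$.
So $u$ can be unclustered in only a small fraction of the steps.

\paragraph{Derandomization:}
This argument tolerates a small \emph{constant} error in every step, and it involves only pairs of coins.
We use multiplicative weights \cite{AHK12} to combine the requirements of all nodes into one quadratic function of the coins.
Given a coloring with $O(1)$ colors in which little weight lies on monochromatic pairs, conditional expectations make this function small enough in $O(1)$ phases.
Using weighted defective colorings in this way goes back to Kawarabayashi and Schwartzman \cite{KS18}, and it underlies the local rounding of \cite{GK21,FGGKR23}.

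Computing such a coloring from scratch takes $O(\log^* n)$ color reductions in the style of Linial and Kuhn \cite{Lin92,Kuh09}.
Our weights change slowly, so we keep all the intermediate colorings and recompute the $i$th one only every $2^i$ steps.
This removes the factor $\log^* n$.
A geometric schedule of recomputation also appears in \cite{GG24}, where it is applied to the bits of the head starts.

\paragraph{Small messages:}
We truncate $Z(u)$ to its $O(\log^{1/4} n)$ largest terms and update the choice of these terms every $\Theta(\log\log n)$ steps.
An update can only increase the sum, and a discarded term cannot become important between two updates.
With so few terms per node, all communication can be pipelined as in the source detection algorithm of Lenzen and Peleg \cite{LP13}.

\subsection{Mathematical Notation}

We write $\log$ for the binary logarithm and $d_H$ for the distance in a graph $H$.
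For $U\subseteq V$, the graph $G^k[U]$ has node set $U$, and two distinct nodes are adjacent in it if their distance in $G$ is at most $k$.
A \emph{clustering} of $H$ is a family of disjoint node sets, called clusters, such that no edge of $H$ joins two different clusters.
Some nodes may be left unclustered.
The clustering has \emph{radius} at most $r$ if every cluster $C$ contains a \emph{center} that is within distance $r$ in $H[C]$ of all nodes of $C$.
Without loss of generality, $N\ge4$ and $S\ge\log N$.

\section{Network Decomposition}
\label{sec:main}

In this section we prove Theorem~\ref{thm:main}.
We derive it from the following more detailed statement, which is also the basis of our other results.

\begin{theorem}
\label{thm:cover}
Let $G$ have $S$-bit identifiers and $O(S)$-bit messages.
Let $U\subseteq V$ be a set whose members know that they belong to it, and suppose that every connected component of $H=G^k[U]$ has at most $N$ nodes.
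For $T=\lceil 2^{22}\ln(4N)\rceil$, one can deterministically compute clusterings $\cC_0,\dots,\cC_{T-1}$ of $H$, each of radius at most $T$, such that every node of $U$ is clustered in more than $T/2$ of them.
Each node learns the identifiers of its centers.
The algorithm takes $O\big(k\log^2N\,(1+\log^*S/\log\log N)\big)$ rounds.
\end{theorem}

\begin{remark}
The size of $G$ plays no role here.
Suppose that $V$ is already divided into at most $N$ parts, each within distance $r$ of its own leader.
Apply the theorem to the set of leaders, with $k+2r$ in place of $k$, and let every part follow its leader.
The resulting clusters have weak diameter $O((k+r)\log N)$ in $G$, and those of one clustering are more than $k$ apart.
\end{remark}

\paragraph{Overall Structure:}
The algorithm runs in steps $t=0,\dots,T-1$.
In step $t$ it outputs $\cC_t$ and chooses a sign $\xi_t(v)\in\{-1,1\}$ for every $v\in U$.
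Section~\ref{sec:walk} shows that two inequalities per node on these signs imply the theorem.
Section~\ref{sec:weights} reduces them to a single inequality per step.
Section~\ref{sec:signs} achieves that inequality using a communication primitive, which is implemented in Section~\ref{sec:comm}.
All decisions in one component of $H$ depend only on that component, so in Sections~\ref{sec:walk}--\ref{sec:signs} we assume that $H$ is connected and $|U|\le N$.

Throughout, we set
\[
\gamma=2^{-11},\qquad J=\text{the largest power of two that is at most }\tfrac14\log T,\qquad K=2^{J+2}.
\]
Thus $\ln(4N)\le\gamma^2T$, $T=O(S)$, $J=\Theta(\log\log N)$, and $K\le4T^{1/4}$.

\subsection{Clusterings from Moving Head Starts}
\label{sec:walk}

\paragraph{Head starts and clusters:}
For $u,v\in U$, define
\[
h_0(v)=T+2,\qquad h_{t+1}(v)=h_t(v)+\frac{1+\xi_t(v)}2,\qquad \val_t(u,v)=h_t(v)-d_H(u,v).
\]
We call $\val_t(u,v)$ the \emph{value} of $v$ for $u$.
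Values never decrease, and $T+2\le h_t(v)\le2T+2$.
The clustering $\cC_t$ consists of the nonempty sets among
\[
C_t(a)=\{u\in U:\ \val_t(u,a)\ge\val_t(u,v)+2\text{ for all }v\in U\setminus\{a\}\},\qquad a\in U.
\]
The next lemma is the standard argument for such sets \cite{EN16}.

\begin{lemma}
\label{lem:clusters}
$\cC_t$ is a clustering of $H$ of radius at most $T$, and $a$ is a center of $C_t(a)$.
\end{lemma}

\begin{proof}
Let $u\in C_t(a)$ and $u'\in C_t(a')$ with $a\ne a'$.
Then
\[
4\le\big(\val_t(u,a)-\val_t(u,a')\big)+\big(\val_t(u',a')-\val_t(u',a)\big)\le2d_H(u,u'),
\]
so the sets are disjoint and non-adjacent.
Moving from $u$ one edge along a shortest path to $a$ raises the value of $a$ by one and every other value by at most one.
Hence the whole path lies in $C_t(a)$.
Since $\val_t(u,a)\ge\val_t(u,u)$, its length is at most $h_t(a)-h_t(u)\le T$.
\end{proof}

\paragraph{Lists:}
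At time $t$, a node $u$ orders the nodes of nonnegative value by decreasing value, breaking ties in favor of smaller identifiers.
Its \emph{$K$-list} consists of the first $K$ of them, or of all of them if there are fewer.
We divide time into \emph{epochs} of $J$ steps, starting at the multiples of $J$.
For $0\le t\le T$, let $\Lambda_t(u)$ be the $K$-list of $u$ at the start of the epoch containing $t$.
This list is nonempty, since $\val_t(u,u)>0$.
For $a\in\Lambda_t(u)$, define the \emph{share} $\pi_t(u,a)$ by
\[
Z_t(u)=\sum_{a\in\Lambda_t(u)}2^{\val_t(u,a)},\qquad \pi_t(u,a)=\frac{2^{\val_t(u,a)}}{Z_t(u)}.
\]
Note that $Z_t(u)$ is a positive integer.
With sums over unordered pairs of distinct nodes, let
\begin{align*}
Q_t(u)&=\sum_{\{a,b\}\subseteq\Lambda_t(u)}\pi_t(u,a)\pi_t(u,b)=\frac12\Big(1-\sum_{a\in\Lambda_t(u)}\pi_t(u,a)^2\Big),\\
\ell_t(u)&=-\sum_{a\in\Lambda_t(u)}\pi_t(u,a)\xi_t(a)+\frac18\sum_{\{a,b\}\subseteq\Lambda_t(u)}\pi_t(u,a)\pi_t(u,b)\,\xi_t(a)\xi_t(b).
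\end{align*}
The quantity $Q_t(u)$ measures how far the shares are from being concentrated on one node.
The \emph{loss} $\ell_t(u)$ would have mean zero if the signs were independent and uniform.
It always satisfies $|\ell_t(u)|\le2$.

\begin{lemma}
\label{lem:growth}
We have $2^{T+2}\le Z_0(u)\le Z_1(u)\le\dots\le Z_T(u)$, and
\[
2\log\frac{Z_{t+1}(u)}{Z_t(u)}\ge1+\frac{Q_t(u)}8-\ell_t(u).
\]
\end{lemma}

\begin{proof}
At time $0$, the node $u$ is first in its own list, so $Z_0(u)\ge2^{T+2}$.
Fix $t$, write $\pi_a=\pi_t(u,a)$ and $\xi_a=\xi_t(a)$, and let $y=\sum_a\pi_a(1+\xi_a)/2\in[0,1]$.
Step $t$ multiplies the sum over the list $\Lambda_t(u)$ by exactly $1+y$.
If a new epoch starts at $t+1$, then the new list maximizes the sum among all sets of at most $K$ nodes of nonnegative value, and the old list is such a set.
In either case, $Z_{t+1}(u)\ge(1+y)Z_t(u)$.

The function $\log(1+y)-y-y(1-y)/8$ vanishes at $0$ and $1$.
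Its second derivative on $[0,1]$ is at most $-1/(4\ln2)+1/4<0$, so the function is nonnegative there.
Moreover, $y(1-y)$ is the sum of $\pi_a\pi_b$ over the pairs with $\xi_a\ne\xi_b$.
Therefore
\[
2\log(1+y)\ge2y+\frac{y(1-y)}4
=1+\sum_a\pi_a\xi_a+\frac18\sum_{\{a,b\}}\pi_a\pi_b(1-\xi_a\xi_b)
=1+\frac{Q_t(u)}8-\ell_t(u).\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:tie}
If $Q_t(u)\le1/8$, then $u$ is clustered in $\cC_t$.
\end{lemma}

\begin{proof}
The squares of the shares sum to at least $3/4$, so some $a\in\Lambda_t(u)$ has share at least $3/4$.
We claim that $2^{\val_t(u,v)}\le Z_t(u)/4$ for every $v\ne a$.
This is clear for $v\in\Lambda_t(u)$.
Let $v\notin\Lambda_t(u)$, and let $\tau$ be the start of the current epoch.
If $\val_\tau(u,v)<0$, then $2^{\val_t(u,v)}\le2^T\le Z_t(u)/4$ by Lemma~\ref{lem:growth}.
Otherwise the list contains $K$ nodes whose values at time $\tau$ were at least that of $v$, and so
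\[
2^{\val_t(u,v)}\le2^J\,2^{\val_\tau(u,v)}\le 2^JZ_\tau(u)/K\le Z_t(u)/4 .
\]
The claim gives $2^{\val_t(u,a)}\ge3\cdot2^{\val_t(u,v)}$.
Values are integers, so $u\in C_t(a)$.
\end{proof}

\begin{lemma}
\label{lem:suffices}
Suppose that every $u\in U$ satisfies
\begin{equation}
\label{eq:goal}
\sum_{t<T}\ell_t(u)\le7\gamma T\qquad\text{and}\qquad\sum_{t<T}\xi_t(u)\le7\gamma T.
\end{equation}
Then every $u\in U$ is clustered in more than $T/2$ of the clusterings.
\end{lemma}

\begin{proof}
By the second inequality, $2h_T(v)\le2(T+2)+T+7\gamma T$ for all $v$.
Together with Lemma~\ref{lem:growth} and the first inequality, this gives
\[
2(T+2)+T+\frac18\sum_{t<T}Q_t(u)-7\gamma T\le2\log Z_T(u)\le2\log N+2(T+2)+T+7\gamma T.
\]
Since $2\log N\le3\gamma^2T\le2\gamma T$, we get $\sum_{t<T}Q_t(u)\le128\gamma T=T/16$.
By Lemma~\ref{lem:tie}, every step in which $u$ is unclustered contributes more than $1/8$ to this sum.
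Hence there are fewer than $T/2$ such steps.
\end{proof}

\subsection{One Inequality per Step}
\label{sec:weights}

Every node $u$ keeps two weights $W_t(u)$ and $A_t(u)$, one for each inequality in \eqref{eq:goal}.
We round them so that all numbers that we later send are integers.
Let $Z_{\max}=N2^{2T+2}$, which bounds every $Z_t(u)$, and let $M=\gamma^{-2}2^TZ_{\max}^2$.
The weights are defined as follows.
\begin{itemize}
\item $W_0(u)$ is the least multiple of $Z_0(u)^2$ that is at least $M$, and $W_{t+1}(u)$ is the least multiple of $Z_{t+1}(u)^2$ that is at least $(1+\gamma\ell_t(u))W_t(u)$.
\item $A_0(u)=M$, and $A_{t+1}(u)=\lceil(1+\gamma\xi_t(u))A_t(u)\rceil$.
\end{itemize}
A weight loses less than half of its value in a step, so it is always at least $2^{-T}M=\gamma^{-2}Z_{\max}^2$.
Rounding up thus adds at most $\gamma^2$ times the old weight:
\begin{equation}
\label{eq:update}
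0\le\frac{W_{t+1}(u)}{W_t(u)}-(1+\gamma\ell_t(u))\le\gamma^2,\qquad
0\le\frac{A_{t+1}(u)}{A_t(u)}-(1+\gamma\xi_t(u))\le\gamma^2.
\end{equation}
In particular, each weight changes by a factor in $[1/2,2]$ per step.
All weights are at most $2^{T+1}M=N^{O(1)}$, so they have $O(\log N)$ bits.
Define
\[
\Phi_t=\sum_{u\in U}\big(W_t(u)+A_t(u)\big),\qquad
\Psi_t=\sum_{u\in U}\big(W_t(u)\ell_t(u)+A_t(u)\xi_t(u)\big).
\]
These sums appear only in the analysis; no node has to compute them.

\begin{lemma}
\label{lem:mw}
If $\Psi_t\le\gamma\Phi_t$ in every step $t$, then \eqref{eq:goal} holds for every $u\in U$.
\end{lemma}

\begin{proof}
By \eqref{eq:update}, we have $\Phi_{t+1}\le(1+\gamma^2)\Phi_t+\gamma\Psi_t\le(1+2\gamma^2)\Phi_t$.
As $\Phi_0\le4NM$, this gives $\Phi_T\le4NMe^{2\gamma^2T}$.
On the other hand, $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, and $|\ell_t(u)|\le2$.
Hence
\[
\Phi_T\ge W_T(u)\ge M\prod_{t<T}(1+\gamma\ell_t(u))\ge M\exp\Big(\gamma\sum_{t<T}\ell_t(u)-4\gamma^2T\Big).
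\]
Comparing the two bounds, we find $\gamma\sum_{t<T}\ell_t(u)\le\ln(4N)+6\gamma^2T\le7\gamma^2T$.
The same calculation with $A_T(u)$ bounds $\sum_{t<T}\xi_t(u)$.
\end{proof}

\subsection{Choosing the Signs}
\label{sec:signs}

\paragraph{Communication along the lists:}
During an epoch, nodes communicate only by the following two operations, which we call \emph{exchanges}.
\begin{enumerate}[(A)]
\item \emph{Broadcast:} Every $a\in U$ sends one $O(S)$-bit message to all $u$ with $a\in\Lambda_t(u)$.
\item \emph{Convergecast:} Every $u\in U$ holds, for each $a\in\Lambda_t(u)$, a vector of $O(S^{3/4})$ integers of $O(\log N+\log S)$ bits each.
Every $a$ learns the sum of the vectors held for it.
\end{enumerate}
We will see in Section~\ref{sec:comm} that an exchange takes $O(kT)$ rounds.
All signs are broadcast once they are chosen, so each $u$ always knows its shares, its losses, and its weights.

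\paragraph{A virtual multigraph:}
Let $\Gamma$ be the multigraph on $U$ that has one edge $e$ between $a$ and $b$ for every $u\in U$ and every pair $\{a,b\}\subseteq\Lambda_t(u)$.
We say that $u$ \emph{keeps} this edge.
Its weight in step $t$ is
\[
\beta_t(e)=W_t(u)\pi_t(u,a)\pi_t(u,b).
\]
For a set $F$ of edges, $\beta_t(F)$ denotes their total weight.
Then $\beta_t(\Gamma)=\sum_uW_t(u)Q_t(u)\le\Phi_t$.
Expanding the definition of $\Psi_t$ gives
\begin{equation}
\label{eq:quadratic}
8\Psi_t=8\sum_{a\in U}\alpha_t(a)\xi_t(a)+\sum_{e=\{a,b\}\in\Gamma}\beta_t(e)\,\xi_t(a)\xi_t(b),
\end{equation}
where $\alpha_t(a)=A_t(a)-\sum_{u:\,a\in\Lambda_t(u)}W_t(u)\pi_t(u,a)$.
Because $Z_t(u)^2$ divides $W_t(u)$, the numbers $\beta_t(e)$ and $W_t(u)\pi_t(u,a)$ are integers of $O(\log N)$ bits.

Within an epoch, the edge set of $\Gamma$ is fixed.
Shares and weights each change by a factor in $[1/2,2]$ per step, so
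\begin{equation}
\label{eq:slow}
\beta_t(e)/8\le\beta_{t+1}(e)\le8\beta_t(e)\qquad\text{whenever $t$ and $t+1$ lie in the same epoch.}
\end{equation}

\paragraph{Reducing the number of colors:}
We need a coloring of $\Gamma$ with a constant number of colors and little monochromatic weight.
These auxiliary colors are unrelated to the colors of the final decomposition.
The basic step is that of \cite{Lin92,Kuh09,KS18}, except that we search for a good evaluation point in two stages to save bandwidth.

\begin{lemma}
\label{lem:reduce}
Let $s$ be a multiple of $4$ with $2^{s/4}=O(S^{3/4})$, and let $s'\le\min\{S,2^{s/3}\}$.
Given a coloring $\varphi'$ of $U$ by $s'$-bit strings, $O(1)$ exchanges in step $t$ suffice to compute a coloring $\varphi$ by $s$-bit strings with the following property.
The edges that are monochromatic under $\varphi$ but not under $\varphi'$ have total weight at most $2^{-s/6}\beta_t(\Gamma)$.
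\end{lemma}

\begin{proof}
Let $p=2^{s/2}$, and let $P_a$ be the polynomial over $\mathbb F_p$ whose coefficients are the bits of $\varphi'(a)$.
For $x\in\mathbb F_p$, let $c(a,x)$ be the total weight of the edges $\{a,b\}$ with $P_a\ne P_b$ and $P_a(x)=P_b(x)$.
Two different polynomials agree in fewer than $s'$ points.
Hence the average of $c(a,x)$ over all $x$ is at most $(s'/p)\deg(a)$, where $\deg(a)$ is the total weight of the edges at $a$.

Split $\mathbb F_p$ into $\sqrt p$ fixed groups of $\sqrt p=2^{s/4}$ points.
After a broadcast of $\varphi'$, the keeper of an edge knows the contribution of that edge to every $c(a,x)$.
In a first convergecast, each $a$ learns the sum of $c(a,x)$ over each group.
It broadcasts the index of a group with the least sum.
In a second convergecast, it learns $c(a,x)$ for the points of that group, and it picks a minimizer $x_a$.
Both convergecasts involve $\sqrt p=O(S^{3/4})$ integers of size at most $s'\beta_t(\Gamma)$, as required.
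By averaging twice, $c(a,x_a)\le(s'/p)\deg(a)$.

Set $\varphi(a)=(x_a,P_a(x_a))$, which has $s$ bits.
An edge $\{a,b\}$ with $\varphi(a)=\varphi(b)$ and $\varphi'(a)\ne\varphi'(b)$ is counted in both $c(a,x_a)$ and $c(b,x_b)$.
These edges therefore weigh at most $\frac12\sum_ac(a,x_a)\le(s'/p)\beta_t(\Gamma)$, and $s'/p\le2^{-s/6}$.
\end{proof}

\begin{lemma}
\label{lem:lazy}
With $O\big(T(1+\log^*S/J)\big)$ exchanges over all $T$ steps, one can maintain a coloring of $U$ with at most $2^{216}$ colors whose monochromatic edges have total weight at most $\gamma\beta_t(\Gamma)$ in every step $t$.
This holds regardless of how the signs are chosen.
\end{lemma}

\begin{proof}
If $S\le216$, we use the identifiers as colors.
Otherwise, start from $S$ and apply the map $s\mapsto\max\{216,\,4\lceil\frac34\log s\rceil\}$ until the value $216$ is reached.
This takes $L=O(\log^*S)$ applications.
Write the resulting numbers as $216=s_0<s_1<\dots<s_L=S$.
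For each $i<L$, the pair $(s,s')=(s_i,s_{i+1})$ satisfies the hypotheses of Lemma~\ref{lem:reduce}.
Since $3\log s+4\le s/2$ for $s>216$, we have $s_{i+1}\ge2s_i$ for $1\le i<L$.
It follows that $s_i\ge108\cdot2^i$ for all $i$.

We maintain colorings $\varphi_0,\dots,\varphi_L$, where $\varphi_i$ uses $s_i$ bits and $\varphi_L$ consists of the identifiers.
Let $J_i=\min\{2^i,J\}$.
At the start of step $t$, we go through $i=L-1,\dots,0$.
Whenever $J_i$ divides $t$, we recompute $\varphi_i$ from $\varphi_{i+1}$ by Lemma~\ref{lem:reduce}.
The total number of recomputations is at most
\[
\sum_{i<L}\Big(\frac T{2^i}+\frac TJ+1\Big)=O\big(T(1+L/J)\big).
\]
Because $J_i$ divides $J_{i+1}$, the current $\varphi_i$ was always derived from the current $\varphi_{i+1}$.
Because $J_i$ divides $J$, this happened in the current epoch.

Fix a step $t$.
Let $F_i$ be the set of edges that are monochromatic under $\varphi_i$ but not under $\varphi_{i+1}$, and let $\tau$ be the last step in which $\varphi_i$ was recomputed.
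Then $t-\tau<2^i$.
By Lemma~\ref{lem:reduce} and two uses of \eqref{eq:slow},
\[
\beta_t(F_i)\le8^{2^i}\beta_\tau(F_i)\le8^{2^i}\,2^{-18\cdot2^i}\beta_\tau(\Gamma)\le2^{-12\cdot2^i}\beta_t(\Gamma).
\]
No edge is monochromatic under $\varphi_L$, so every edge that is monochromatic under $\varphi_0$ lies in some $F_i$.
Finally, $\sum_{i\ge0}2^{-12\cdot2^i}\le2^{-11}=\gamma$, so $\varphi_0$ is the desired coloring.
\end{proof}

\paragraph{Fixing the signs color by color:}
It remains to use this coloring.

\begin{lemma}
\label{lem:round}
Given the coloring of Lemma~\ref{lem:lazy}, signs with $\Psi_t\le\gamma\Phi_t$ can be chosen with $O(1)$ exchanges.
\end{lemma}

\begin{proof}
We process the colors in a fixed order.
When the color of $a$ is processed, $a$ uses one convergecast to learn
\[
g(a)=8\alpha_t(a)+\sum_{\substack{e=\{a,b\}\in\Gamma\\ b\text{ has an earlier color}}}\beta_t(e)\,\xi_t(b).
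\]
It then chooses $\xi_t(a)$ so that $\xi_t(a)g(a)\le0$, and broadcasts this sign.
Every edge whose endpoints have different colors is counted in exactly one $g(a)$.
By \eqref{eq:quadratic},
\[
8\Psi_t=\sum_{a\in U}\xi_t(a)g(a)+\sum_{\text{monochromatic }e=\{a,b\}}\beta_t(e)\,\xi_t(a)\xi_t(b)\le\gamma\beta_t(\Gamma)\le\gamma\Phi_t.\qedhere
\]
\end{proof}

\subsection{Implementation with Small Messages}
\label{sec:comm}

The following lemma adapts the pipelining of Lenzen and Peleg \cite{LP13} to head starts and to the graph $H=G^k[U]$.
Here $H$ need not be connected.

\begin{lemma}
\label{lem:comm}
Given the current head starts, all nodes of $U$ can learn their $K$-lists, together with the values of the listed nodes, in $O(kT)$ rounds.
The same holds for $2$-lists.
Afterwards, each exchange along these lists takes $O(kT)$ rounds.
\end{lemma}

\begin{proof}
We first replace $H$ by a layered directed graph that $G$ can simulate.
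Layer $0$ has a vertex $(u,0)$ for every $u\in U$.
For $1\le j<k$, layer $j$ has a vertex $(x,j)$ for every $x\in V$.
There is an arc from $(x,j)$ to $(x',(j+1)\bmod k)$ whenever both vertices exist and $d_G(x,x')\le1$.
Node $x$ simulates all vertices $(x,j)$.
The directed distance from $(a,0)$ to $(u,0)$ is $k\,d_H(a,u)$.

Write $h$ for the current head starts and put $B=k(2T+2)$.
For a vertex $w$ and $a\in U$, let
\[
D(w,a)=B-k\,h(a)+\operatorname{dist}\big((a,0),w\big)\ge0 .
\]
When it is finite, this number is congruent modulo $k$ to the layer of $w$.
The \emph{list} of $w$ consists of the first $K$ nodes $a$ with $D(w,a)\le B$, or of all of them if there are fewer, ordered by $D(w,a)$ and then by identifier.
For $w=(u,0)$ we have $D(w,a)=B-k\val(u,a)$, so this is the $K$-list of $u$.
Let $\rho(w,a)\ge1$ denote the position of $a$ in the list of $w$.

Suppose that $a$ is in the list of $w\ne(a,0)$.
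Then $w$ has an in-neighbor $w'$ with $D(w',a)=D(w,a)-1$.
For any such $w'$, every node $v$ that precedes $a$ at $w'$ also precedes $a$ at $w$, because $D(w,v)\le D(w',v)+1$.
Therefore
\begin{equation}
\label{eq:rank}
a\text{ is in the list of }w',\qquad\text{and}\qquad\rho(w',a)\le\rho(w,a).
\end{equation}

\paragraph{Computing the lists:}
Vertices announce pairs $(a,D)$ to their out-neighbors.
The \emph{estimate} of $w$ for $a$ is the least $D+1$ over all pairs $(a,D)$ that $w$ has received, except that $w=(a,0)$ uses the correct number $B-kh(a)$ from the start.
Consider a round $\theta$ and a vertex $w$ that has made $\rho-1<K$ announcements.
Among the nodes that it has not announced, $w$ picks the one with the least estimate, breaking ties by identifier.
It announces this node and its estimate $D$ if $D\le B$ and $D+k\rho=\theta$.

We claim that $w$ announces exactly its list, and that it announces $(a,D(w,a))$ in round $D(w,a)+k\rho(w,a)$.
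Assume this holds for all rounds before $\theta$.
Then no estimate is too small, and $w$ has announced the first $\rho-1$ entries of its list for some $\rho$.
If the list has no further entry, $w$ stays silent.
Otherwise let $a$ be entry number $\rho$, so that $D(w,a)+k\rho\ge\theta$.
All estimates for unannounced nodes are at least $D(w,a)$, so $w$ is silent if the inequality is strict.
Suppose that equality holds.
Either $w=(a,0)$, or by \eqref{eq:rank} the vertex $w'$ has already announced $a$.
So the estimate for $a$ is correct, and $w$ picks and announces $a$.
This proves the claim.

The procedure ends by round $B+kK=O(kT)$.
A vertex of layer $j$ speaks only in rounds congruent to $j$ modulo $k$, so every node of $G$ sends at most one announcement per round.
It suffices to send an identifier and $\lfloor D/k\rfloor$, which together have $O(S)$ bits.
The same procedure computes $2$-lists.

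\paragraph{Exchanges:}
For each $a$ in its list, a vertex $w\ne(a,0)$ chooses as its \emph{parent} an in-neighbor that supplied the correct estimate.
This defines a tree rooted at $(a,0)$ on the vertices that list $a$.
A broadcast simply repeats the schedule of the announcements, with the message of $a$ attached.

For a convergecast, at most $N$ vectors are added for each $a$, so partial sums still have $O(\log N+\log S)$ bits per entry.
Split the entries into $m=O\big(1+(\log N+\log S)/S^{1/4}\big)$ parts, each of which fits in one message along with the identifier of $a$.
For $1\le i\le m$, the vertex $w$ sends part $i$ of the sum over its subtree to its parent for $a$ in round
\[
k(2T+3+mK)-D(w,a)-k\big(m(\rho(w,a)-1)+i\big).
\]
By \eqref{eq:rank}, the children of $w$ send this part strictly earlier.
For fixed $w$, different pairs $(a,i)$ use different rounds, because $D(w,a)$ is nondecreasing along the list.
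Different layers use different residues modulo $k$.
So each node of $G$ sends at most one message per round.
Finally, $K\le4T^{1/4}$ and $T=O(S)$ give $mK=O(T)$, and the convergecast takes $O(kT)$ rounds.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:cover} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
In step $t$, the nodes do the following.
\begin{enumerate}
\item They compute their $2$-lists.
The largest value is at least $T+2$, so these lists determine $\cC_t$.
\item If $J$ divides $t$, they compute the lists $\Lambda_t(u)$.
They then compute $W_t(u)$ and $A_t(u)$ locally.
\item They update the coloring as in Lemma~\ref{lem:lazy} and choose the signs as in Lemma~\ref{lem:round}.
\end{enumerate}
By Lemma~\ref{lem:clusters}, each $\cC_t$ is a clustering of radius at most $T$.
By Lemmas~\ref{lem:round}, \ref{lem:mw}, and \ref{lem:suffices}, every node is clustered more than $T/2$ times.
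In total there are $O(T)$ list computations and $O(T(1+\log^*S/J))$ exchanges.
Each takes $O(kT)$ rounds by Lemma~\ref{lem:comm}, which gives the stated running time.
\end{proof}

To obtain trees in $G$, we enlarge the clusters as in \cite{GK18,GP19}.

\begin{lemma}
\label{lem:trees}
Let a clustering of $G^k[U]$ of radius at most $T$ be given, in which every clustered node knows its center.
For each cluster $C$, let $C^+$ be the set of nodes within distance $\lfloor k/2\rfloor$ of $C$ in $G$.
The sets $C^+$ are disjoint, and in $O(kT)$ rounds one can compute a spanning tree of each $G[C^+]$ that is rooted at the center and has depth at most $k(T+1)$.
\end{lemma}

\begin{proof}
Different clusters are more than $k$ apart, so the sets $C^+$ are disjoint.
Their members can therefore learn their center by $\lfloor k/2\rfloor$ rounds of flooding.
A path of length at most $k$ between two nodes of $C$ lies entirely in $C^+$.
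Hence every node of $C^+$ is within distance $kT+\lfloor k/2\rfloor$ of the center in $G[C^+]$, and a breadth-first search inside $C^+$ gives the tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:cover} with $U=V$, and apply Lemma~\ref{lem:trees} to each $\cC_t$.
The color of a node is the first $t$ for which it is clustered in $\cC_t$.
For each $C\in\cC_t$, the nodes of $C$ with color $t$, if there are any, form one cluster of the decomposition, and this cluster uses the tree of $C$.
There are $T$ colors.
Clusters of one color are non-adjacent in $G^k$, have weak diameter at most $2T$ in $G^k$, and have vertex-disjoint trees.
\end{proof}

\section{Implications on Strong Diameter}
\label{sec:strong}

The clusters of Theorem~\ref{thm:cover} have small strong diameter, but they may fall apart when the nodes of earlier colors are removed.
We therefore cluster the remaining nodes of each cluster again.
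A node that has missed several opportunities to be colored is given a larger weight, which keeps the number of colors at $T$.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Compute $\cC_0,\dots,\cC_{T-1}$ by Theorem~\ref{thm:cover}, with $U=V$ and $N=n$, together with the trees of Lemma~\ref{lem:trees}.
Initially, every node is uncolored and has weight $1$.
We run stages $t=0,\dots,T-1$.

\paragraph{One Stage:}
Let $U_t$ be the set of uncolored nodes that are clustered in $\cC_t$.
Apply Theorem~\ref{thm:cover} to $G^k[U_t]$, obtaining clusterings $\cD_0,\dots,\cD_{T-1}$.
Each of their clusters is connected in $G^k[U_t]$, so it lies within a single cluster of $\cC_t$.
By averaging, for each $C\in\cC_t$ there is an index $j$ such that $\cD_j$ clusters at least half of the weight of $C\cap U_t$.
The center of $C$ picks such an index, and the clusters of $\cD_j$ inside $C$ receive color $t$.
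The nodes of $U_t$ that remain uncolored double their weights.

\paragraph{Analysis:}
Two clusters of color $t$ either belong to the same $\cD_j$ or lie in different clusters of $\cC_t$.
In both cases they are non-adjacent in $G^k$.
Each has strong diameter at most $2T$ in $G^k$.
The total weight of the uncolored nodes never increases, so it is always at most $n$.
A node that is still uncolored at the end has doubled its weight more than $T/2$ times.
This is impossible, because $2^{T/2}>n$.

\paragraph{Round Complexity:}
In \CONGEST{}, computing the clusterings $\cD_j$ takes $O(k\log^2n)$ rounds per stage.
To pick $j$, the center of $C$ collects $T$ sums of $O(\log n)$ bits over its tree, which takes $O(kT)$ rounds with pipelining.
The total is $O(k\log^3n)$ rounds.

In \LOCAL{}, the center of $C$ instead collects the graph $G^k[C\cap U_t]$, with its identifiers and weights, in $O(kT)$ rounds.
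It simulates the algorithm of Theorem~\ref{thm:cover} on this graph without communication and sends back the result.
The total is $O(k\log^2n)$ rounds.
\end{proof}

\begin{thebibliography}{GGHIR23}
\small

\bibitem[AGLP89]{AGLP89}
B.~Awerbuch, A.~V. Goldberg, M.~Luby, and S.~A. Plotkin.
Network decomposition and locality in distributed computation.
In \emph{FOCS}, 1989.

\bibitem[AHK12]{AHK12}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
\emph{Theory of Computing}, 8, 2012.

\bibitem[AP90]{AP90}
B.~Awerbuch and D.~Peleg.
Sparse partitions.
In \emph{FOCS}, 1990.

\bibitem[CD26]{CD26}
Y.-J. Chang and N.~Dolatabadi.
Introvert clustering for distributed graph algorithms.
arXiv:2609.10044, 2026.

\bibitem[CG21]{CG21}
Y.-J. Chang and M.~Ghaffari.
Strong-diameter network decomposition.
In \emph{PODC}, 2021.

\bibitem[Elk04]{Elk04}
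M.~Elkin.
A faster distributed protocol for constructing a minimum spanning tree.
In \emph{SODA}, 2004.

\bibitem[EN16]{EN16}
M.~Elkin and O.~Neiman.
Distributed strong diameter network decomposition.
In \emph{PODC}, 2016.

\bibitem[FGGKR23]{FGGKR23}
S.~Faour, M.~Ghaffari, C.~Grunau, F.~Kuhn, and V.~Rozho\v{n}.
Local distributed rounding: Generalized to MIS, matching, set cover, and beyond.
In \emph{SODA}, 2023.

\bibitem[GG24]{GG24}
M.~Ghaffari and C.~Grunau.
Near-optimal deterministic network decomposition and ruling set, and improved MIS.
In \emph{FOCS}, 2024. arXiv:2410.19516.

\bibitem[GGHIR23]{GGHIR23}
M.~Ghaffari, C.~Grunau, B.~Haeupler, S.~Ilchi, and V.~Rozho\v{n}.
Improved distributed network decomposition, hitting sets, and spanners, via derandomization.
In \emph{SODA}, 2023. arXiv:2209.11669.

\bibitem[GGR21]{GGR21}
M.~Ghaffari, C.~Grunau, and V.~Rozho\v{n}.
Improved deterministic network decomposition.
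In \emph{SODA}, 2021.

\bibitem[GK18]{GK18}
M.~Ghaffari and F.~Kuhn.
Derandomizing distributed algorithms with small messages: Spanners and dominating set.
In \emph{DISC}, 2018.

\bibitem[GK21]{GK21}
M.~Ghaffari and F.~Kuhn.
Deterministic distributed vertex coloring: Simpler, faster, and without network decomposition.
In \emph{FOCS}, 2021.

\bibitem[GKM17]{GKM17}
M.~Ghaffari, F.~Kuhn, and Y.~Maus.
On the complexity of local distributed graph problems.
In \emph{STOC}, 2017.

\bibitem[GP19]{GP19}
M.~Ghaffari and J.~Portmann.
Improved network decompositions using small messages with applications on MIS, neighborhood covers, and beyond.
In \emph{DISC}, 2019. arXiv:1908.03500.

\bibitem[KP98]{KP98}
S.~Kutten and D.~Peleg.
Fast distributed construction of small $k$-dominating sets and applications.
\emph{Journal of Algorithms}, 28(1), 1998.

\bibitem[KS18]{KS18}
K.~Kawarabayashi and G.~Schwartzman.
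Adapting local sequential algorithms to the distributed setting.
In \emph{DISC}, 2018.

\bibitem[Kuh09]{Kuh09}
F.~Kuhn.
Weak graph colorings: distributed algorithms and applications.
In \emph{SPAA}, 2009.

\bibitem[Lin92]{Lin92}
N.~Linial.
Locality in distributed graph algorithms.
\emph{SIAM Journal on Computing}, 21(1), 1992.

\bibitem[LP13]{LP13}
C.~Lenzen and D.~Peleg.
Efficient distributed source detection with limited bandwidth.
In \emph{PODC}, 2013.

\bibitem[LS93]{LS93}
N.~Linial and M.~Saks.
Low diameter graph decompositions.
\emph{Combinatorica}, 13(4), 1993.

\bibitem[MPU23]{MPU23}
Y.~Maus, S.~Peltonen, and J.~Uitto.
Distributed symmetry breaking on power graphs via sparsification.
In \emph{PODC}, 2023. arXiv:2302.06878.

\bibitem[MPX13]{MPX13}
G.~L. Miller, R.~Peng, and S.~C. Xu.
Parallel graph decompositions using random shifts.
In \emph{SPAA}, 2013.

\bibitem[Pel00]{Pel00}
D.~Peleg.
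\emph{Distributed Computing: A Locality-Sensitive Approach}.
SIAM, 2000.

\bibitem[PS92]{PS92}
A.~Panconesi and A.~Srinivasan.
Improved distributed algorithms for coloring and network decomposition problems.
In \emph{STOC}, 1992.

\bibitem[REGH22]{REGH22}
V.~Rozho\v{n}, M.~Elkin, C.~Grunau, and B.~Haeupler.
Deterministic low-diameter decompositions for weighted graphs and distributed and parallel applications.
In \emph{FOCS}, 2022.

\bibitem[RG20]{RG20}
V.~Rozho\v{n} and M.~Ghaffari.
Polylogarithmic-time deterministic network decomposition and distributed derandomization.
In \emph{STOC}, 2020.

\end{thebibliography}

\appendix

\section{Sparse Neighborhood Cover}
\label{app:cover}

The reductions in the appendices are known \cite{GK18,GP19,Elk04,GKM17}.
We include them to verify the resulting bounds.

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Apply Theorem~\ref{thm:cover} and Lemma~\ref{lem:trees} with $U=V$ and with $2k$ in place of $k$.
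This takes $O(k\log^2n)$ rounds.
The cover consists of the sets $C^+$ from all $T$ clusterings.
Each of them has a spanning tree of depth $O(k\log n)$.
The sets that come from one clustering are disjoint, so a node lies in at most $T$ sets.
Every node $u$ belongs to some cluster $C$, and then $C^+$ contains the ball of radius $k$ around $u$.
\end{proof}

\subsection{Applications to MST}

Let $G$ be connected, with distinct edge weights of $O(\log n)$ bits.
As in \cite{GP19}, its \emph{MST-radius} $\mu$ is the least positive integer such that every edge outside the minimum spanning tree is the heaviest edge of some cycle of length at most $\mu$.
We use the deterministic algorithm of Kutten and Peleg \cite{KP98}, which computes the MST of a graph with diameter $D$ and at most $n$ nodes in $O(D+\sqrt n\log^*n)$ rounds of \CONGEST{}.

\begin{corollary}
\label{cor:mst}
If all nodes know $\mu$, then the MST can be computed deterministically in $O(\mu\log^2n+\sqrt n\log n\log^*n)$ rounds of \CONGEST{}.
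\end{corollary}

\begin{proof}
Compute the cover above with $k=\mu$.
For each of the $T$ clusterings in turn, run the algorithm of \cite{KP98} on the disjoint graphs $G[C^+]$.
This takes $O(\mu\log n+\sqrt n\log^*n)$ rounds per clustering.
Discard every edge that lies in some $G[C^+]$ but not in the MST of that subgraph.
A discarded edge is the heaviest edge of a cycle, so it is not in the MST of $G$.
Conversely, an edge outside the MST of $G$ is the heaviest edge of a cycle of length at most $\mu$.
This cycle lies within some $G[C^+]$, so the edge is discarded.
\end{proof}

\section{Sequential Local Algorithms}

An \textsf{SLOCAL} algorithm of locality $r$ \cite{GKM17} processes the nodes one at a time and must be correct for every order.
When a node is processed, the algorithm reads the ball of radius $r$ around it, including the states written there so far, and writes the state and output of that node.

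\begin{corollary}
\label{cor:slocal}
A deterministic \textsf{SLOCAL} algorithm of locality $r\ge1$ can be simulated deterministically in $O(r\log^2n)$ rounds of \LOCAL{}.
\end{corollary}

\begin{proof}
Decompose $G^r$ by Theorem~\ref{thm:main} and go through the $O(\log n)$ colors in order.
For each cluster of the current color, the root of its tree collects everything within distance $r$ of the cluster, processes the nodes of the cluster in some order, and returns the results.
This takes $O(r\log n)$ rounds per color.
Clusters of one color are more than $r$ apart, so none of them reads a state that another one writes.
The outcome is therefore that of a sequential execution.
\end{proof}

\end{document}
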